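\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\hot}{\mathbin{\widehat\otimes}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Nlc}{Nlc}
\DeclareMathOperator{\Nq}{Nq}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\dv}{div}

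\title{A splitting theorem for singularities admitting an endomorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14B05, 14E30, 32H50}
\keywords{endomorphism, superattracting germ, klt singularity, quotient singularity}

\begin{document}

\begin{abstract}
Let $X$ be a normal singularity, and let $f\colon X\to X$ be a finite morphism. We show that a quasi-\'etale cover of $X$ is formally a flat family with normal central fibre, such that $f$ is invertible on the base and superattracting on that fibre. If $X$ is of klt type, the family is a product. It follows that an endomorphism of a normal variety is, up to iteration, either \'etale or superattracting at each generic point of the locus of non-quotient singularities.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main result}

By an endomorphism of a normal complex variety $X$ we mean a finite surjective morphism $f\colon X\to X$. Wahl \cite{Wah90} discovered that a normal surface singularity with a non-invertible endomorphism is log-canonical, see also \cite{Fav10}. Isolated singularities of higher dimension were studied in \cite{BDF12, Zha17}. For non-isolated singularities the basic result is due to Broustet and H\"oring.

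\begin{theorem}\label{theoremBH}\cite[Thm.1.2]{BH14}
Let $f$ be a non-invertible endomorphism of a normal $\Q$-Gorenstein variety $X$. After passing to an iterate, every irreducible component $Z$ of the non-lc locus satisfies $f^{-1}(Z)=Z$ and $\deg(f|_Z)=\deg(f)$.
\end{theorem}

Yoshikawa treated varieties that are not $\Q$-Gorenstein \cite{Yos22}, and recently constructed Calabi--Yau boundaries from int-amplified endomorphisms \cite{Yos26}. Kawakami, Witaszek and Yoshikawa \cite{KWY26} showed that a normal isolated singularity with a superattracting endomorphism is pre-$m$-Du Bois for every $m$.

These theorems bound invariants of the singularities. They all have to allow for, or exclude, one construction: if $Y$ is an arbitrary singularity and $F$ has a non-invertible endomorphism, then so does $Y\times F$. In this paper we prove a structure theorem, which shows that every endomorphism of a normal singularity is built from an invertible part and a superattracting part in essentially this way.

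We work with \emph{germs} $X=\Spec A$, where $(A,\m)$ is a complete noetherian local domain whose residue field is algebraically closed of characteristic zero. An endomorphism of $X$ is a finite morphism $f\colon X\to X$. It is \emph{superattracting} if $(f^e)^*\m\subset\m^2$ for some $e$, i.e.\ if its differential is nilpotent. We do not ask that $f$ preserves a coefficient field. Thus the results apply not only at a fixed point of an algebraic or holomorphic map, but also at the generic point of a periodic subvariety.

\begin{theorem}\label{theoremstructure}
Let $f$ be an endomorphism of a normal germ $X$. Then there exist a finite Galois cover $\tilde X\to X$ that is \'etale in codimension one, a lifting $\tilde f\colon\tilde X\to\tilde X$ of $f$, and a flat morphism
$$
\pi\colon\tilde X\to Y
$$
onto a normal germ, admitting a section, with the following properties:
\begin{enumerate}
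\item[a)] We have $\pi\circ\tilde f=g\circ\pi$ for an automorphism $g$ of $Y$.
\item[b)] The scheme-theoretic central fibre $F$ is normal, and $\tilde f|_F$ is superattracting of degree $\deg(f)$.
\end{enumerate}
\end{theorem}

There is no assumption on $K_X$, on the singular locus or on the eigenvalues of $f$. For log terminal singularities the family is trivial.

\begin{theorem}\label{theoremsplitting}
In the situation of Theorem \ref{theoremstructure}, suppose that $X$ is of klt type, or that $K_X$ is $\Q$-Cartier and $F$ is of klt type. Then there is an isomorphism of germs over $Y$
$$
\tilde X\simeq Y\times F.
$$
\end{theorem}

The product is the completed one, over any coefficient field of $Y$. The cover cannot be avoided: consider the map $(u,t)\mapsto(u,t^3)$ on $\C^2/\{\pm1\}$. The klt hypothesis cannot be dropped either: multiplication by two acts on the cones over a non-isotrivial family of elliptic curves. Note also that $\tilde f$ is in general a skew product, such as $(u,t)\mapsto(u,t^2+u)$.

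Denote by $\Nq(X)$ the closed set where a variety $X$ fails to have quotient singularities. It contains the non-lc locus, and the splitting theorem gives a counterpart of Theorem \ref{theoremBH} for this much larger set.

\begin{corollary}\label{corollaryglobal}
Let $f$ be an endomorphism of a normal variety $X$, and let $Z$ be an irreducible component of $\Nq(X)$. After passing to an iterate we have $f^{-1}(Z)=Z$, and exactly one of the following holds:
\begin{enumerate}
\item[a)] $f$ is \'etale at the generic point of $Z$, and $\deg(f|_Z)=\deg(f)$;
\item[b)] $f^*\mathcal I_Z\subset\mathcal I_Z^2$ at the generic point of $Z$.
\end{enumerate}
If $X$ is projective and $f$ is polarised of degree at least two, then b) holds.
\end{corollary}

The total invariance is a direct consequence of a recent theorem on finite images of smooth germs \cite{Fin26}; our contribution is the dichotomy. In particular a normal isolated singularity with an endomorphism that is neither invertible nor superattracting is a quotient singularity (Corollary \ref{corollaryquotient}). In dimension two this is a result of Gignac and Ruggiero \cite[Thm.6.3]{GR21}, whose analysis rests on the classification of log-canonical surface singularities.

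\subsection{Technique and generalisations}

Fitting's lemma gives a retraction of $X$ onto a germ $X_0$ on which $f$ is invertible. For smooth germs this is the formal version of a stable foliation, cf.\ \cite{Rug12} for the plane. For singular germs it is not even clear that the fibres have constant dimension, and the proof has three steps.

First we show, by the argument behind the uniform Chevalley theorem \cite{HKV09}, that the central fibre is irreducible and that no non-constant rational function on it factors through all the iterates of $f$. Hence the transversal slices to the fibre have no moduli, and the general slice provides the cover $Y\to X_0$.

Secondly we observe that $f$ acts both injectively and nilpotently on the obstructions to flatness and normality. Arguments of this kind are familiar for the Frobenius morphism and for superattracting maps \cite{AIM06, KWY26}.

Thirdly we prove an analogue of strong $F$-regularity for $f$, modelled on test ideals and splitting primes \cite{AE05}. It allows us to remove the denominators from a meromorphic connection on the family.

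Our results reduce the study of singularities with an endomorphism to automorphisms and to families of superattracting germs. We do not classify the latter. Moreover the decomposition is formal, and we make no claim about its convergence.

\section{Notation and basic results}

We use the terminology of \cite{KM98}. A finite surjective morphism is quasi-\'etale if it is \'etale in codimension one. For an endomorphism $f$ of a germ $X=\Spec A$ we set $\varphi:=f^*\colon A\to A$. This homomorphism is local and injective, and it is bijective on the residue field.

\subsection{Germs and their singularities}

Let $\q$ be a point of a normal germ or variety $X$. The \emph{transversal germ} $X_{(\q)}=\Spec A_{(\q)}$ is the completion of the strict henselisation at $\q$. By excellence the morphism $X_{(\q)}\to X$ is regular, so $X_{(\q)}$ is a normal germ. If $f(\q')=\q$, then $f$ induces a finite surjective morphism $X_{(\q')}\to X_{(\q)}$, after choosing an identification of the algebraically closed residue fields. Likewise, if $k\subset A$ is a coefficient field and $L/k$ is a field extension, then $A\to A\hot_kL$ is regular. In particular $A\hot_kL$ is a normal domain if $A$ is.

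Log resolutions exist for germs \cite{Tem08}, and the relative Kawamata--Viehweg vanishing theorem and Bertini's theorem hold on them \cite{Mur25}, \cite[\S10]{LM22}. If $K_X+\Gamma$ is $\Q$-Cartier, we write $a(v,\Gamma)$ for the \emph{log} discrepancy of a divisorial valuation $v$. The germ $X$ is \emph{of klt type} if $(X,\Gamma)$ is klt for some effective $\Q$-divisor $\Gamma$. This property passes to transversal germs and to quasi-\'etale covers. Let $R_e$ be the ramification divisor of $f^e$. The computation in \cite[Prop.5.20]{KM98} gives
\begin{equation}\label{discrepancy}
a\bigl(w,(f^e)^*\Gamma-R_e\bigr)=a(w\circ\varphi^e,\Gamma).
\end{equation}

A germ is a \emph{quotient singularity} if its ring is $k[[z_1,\dots,z_n]]^G$ for a finite group $G\subset\mathrm{GL}_n(k)$. The next statement is used only for Corollaries \ref{corollaryglobal} and \ref{corollaryquotient}.

\begin{theorem}\label{theoremgurjar}\cite[Prop.3.1]{Fin26}
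A normal germ that is the image of a regular germ under a finite surjective morphism is a quotient singularity.
\end{theorem}

We also need a standard limit argument.

\begin{lemma}\label{lemmalimit}
Let $k$ be algebraically closed, and let $B$ and $C$ be complete noetherian local $k$-algebras with residue field $k$, both algebras over some ring $\Lambda$. Suppose that for every $n$ the algebras $B/\m_B^n$ and $C/\m_C^n$ become isomorphic over an extension field of $k$, compatibly with $\Lambda$. Then $B\simeq C$, compatibly with $k$ and $\Lambda$.
\end{lemma}

\begin{proof}
The isomorphisms of the $n$-th truncations form a non-empty $k$-scheme $T_n$ of finite type, which is a torsor under an algebraic group. For $n'\ge n$ the images of $T_{n'}(k)$ in $T_n(k)$ form a decreasing sequence of cosets of closed subgroups, so they stabilise. Hence $\varprojlim T_n(k)$ is not empty.
\end{proof}

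\subsection{The invertible part of an endomorphism}

\begin{lemma}\label{lemmafitting}
Let $f$ be an endomorphism of a germ $\Spec A$. Set
$$
A_0:=\bigcap_e\varphi^e(A),\qquad I:=\{a\in A\mid\varphi^e(a)\to0\}.
$$
Then $I$ is an ideal, $A=A_0\oplus I$, and $\varphi$ is an automorphism of the subring $A_0$. For every $M$ we have $\varphi^e(I)\subset\m^M$ for $e\gg0$.
\end{lemma}

\begin{proof}
On the Artin ring $A/\m^M$ the kernels of the $\varphi^e$ stabilise to an ideal $I_M$. Fix a large $e$ and let $A_M$ be the image of $\varphi^e$, an Artin local ring with the same residue field. Then $\varphi$ is injective on $A_M$. If $k\subset A_M$ is a coefficient field, so is $\varphi(k)$, and $\varphi(A_M)$ is a $\varphi(k)$-subspace whose dimension is the length of $A_M$. Thus $\varphi$ is bijective on $A_M$, and $A/\m^M=A_M\oplus I_M$. These decompositions are compatible, and we pass to the limit over $M$.
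\end{proof}

We call $A=A_0\oplus I$ the \emph{Fitting decomposition}; it does not change when we iterate $f$. Since $A_0\simeq A/I$, the scheme $X_0:=\Spec A_0$ is a germ. It is a retract of $X$, so it is normal if $X$ is. Its maximal ideal $\m_0$ satisfies $\varphi(\m_0)=\m_0$. The map $f$ is invertible if and only if $I=0$, and superattracting if and only if $\m_0=0$.

\begin{definition}
An \emph{$e$-trace} is an additive map $\tau\colon A\to A$ such that $\tau(\varphi^e(a)b)=a\,\tau(b)$ for all $a,b\in A$.
\end{definition}

Every $e$-trace preserves $\fa A$ if $\fa\subset A_0$ and $\varphi(\fa)=\fa$. Suppose that $X$ is normal. The field trace of $f^e$, divided by the degree, is an $e$-trace $t_e$ with $t_e\circ\varphi^e=\mathrm{id}$. More generally $b\mapsto t_e(ub)$ is an $e$-trace for every $u\in H^0(X,\sO_X(R_e))$.

\subsection{Endomorphisms and inert points}

\begin{definition}
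A point $\q$ is \emph{totally periodic} if its closure $Z$ satisfies $f^{-e}(Z)=Z$ for some $e\ge1$. It is \emph{inert} if moreover $f^e$ is \'etale at $\q$, i.e.\ induces an automorphism of $X_{(\q)}$.
\end{definition}

\begin{lemma}\label{lemmainvariance}
Let $f$ be an endomorphism of a normal germ or variety, and let $Z$ be a closed set with $f^{-1}(Z)\subset Z$. Then the generic points of $Z$ are totally periodic.
\end{lemma}

\begin{proof}
The decreasing sequence $f^{-e}(Z)$ stabilises, so $f^{-1}(Z)=Z$ by surjectivity. The finite surjective map $Z\to Z$ permutes the irreducible components $Z_i$, and we can suppose that it fixes them. By going-down every component of $f^{-1}(Z_i)$ dominates $Z_i$, so it lies in no $Z_j$ with $j\ne i$.
\end{proof}

\begin{lemma}\label{lemmafibres}
Let $f$ be an endomorphism of a normal germ $\Spec A$. Suppose that for infinitely many $e$ the function $h\in A$ vanishes on some scheme-theoretic fibre of $f^e$. Then $h\in\sqrt{\m_0A}$.
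\end{lemma}

\begin{proof}
By Rees' form of Izumi's theorem \cite{Ree89} there is a constant $C$ such that $\mult(A/a)\le C\ord_\m(a)$ for all non-zero $a\in\m$. If $a$ lies in the integral closure of $\q^jA_\q$ for some prime $\q$, then semicontinuity of the multiplicity \cite[(40.1)]{Nag62} gives $\mult(A/a)\ge\mult(A_\q/a)\ge j$. Thus $\ord_\m(a)\ge j/C$, independently of $\q$.

Suppose that $h$ vanishes on the fibre of $f^e$ over $\q$. The characteristic polynomial of $h$ with respect to $f^e$ gives an equation
$$
h^N+\varphi^e(a_1)h^{N-1}+\dots+\varphi^e(a_N)=0,\qquad a_j\in A.
$$
All the conjugates of $h$ lie in the extension of $\q A_\q$ to a Galois closure, so $a_j$ is integral over $\q^jA_\q$. Hence $\ord_\m(a_j)\ge j/C$.

Assume that $h\notin\p$ for some prime $\p\supset\m_0$. Then $\p\neq\m$, so we can choose a discrete valuation $w$ of $A/\p$ centred at the maximal ideal. The equation implies $w(h)\ge w(\varphi^e(\m))/C$. Since $\m=\m_0\oplus I$, the right hand side tends to infinity, a contradiction.
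\end{proof}

\begin{proposition}\label{propositioninert}
Let $f$ be an endomorphism of a normal germ $\Spec A$.
\begin{enumerate}
\item[a)] If $\fa\subset\m_0$ is an ideal of $A_0$ with $\varphi(\fa)=\fa$, the minimal primes of $\fa A$ are inert.
\item[b)] The ideal $\p:=\sqrt{\m_0A}$ is an inert prime, and it contains every inert prime.
\item[c)] If $K:=\Frac(A/\p)$, then $\bigcap_e\varphi^e(K)=A_0/\m_0$.
\end{enumerate}
\end{proposition}

\begin{proof}
a) A minimal prime $\q$ of $\fa A$ is totally periodic by Lemma \ref{lemmainvariance}. So an iterate of $f$ acts on $D:=A_{(\q)}$, with Fitting decomposition $D=D_0\oplus J$. We have $A_0\subset D_0$, and $\fa D$ is primary to the maximal ideal. Thus $D$ is finite over $D_0$, and $D/J\simeq D_0$ has the same dimension as the domain $D$. Hence $J=0$.

b) If $\q$ is inert, the reduced point $\q$ is a fibre of infinitely many iterates. Hence $\q\subset\sqrt{\m_0A}$ by Lemma \ref{lemmafibres}. By a) this applies to every minimal prime of $\m_0A$, so there is only one.

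c) The map $\varphi$ is superattracting on $A/\p$, hence on its normalisation $D$. Thus $D_0$ is the field $A_0/\m_0$. Let $u\ne0$ be of the form $u=\varphi^e(u_e)$ for every $e$, and choose a non-zero $h\in D\cap uD$. If $u$ vanishes along some divisor of $\Spec D$, then $u_e$ vanishes along some prime divisor $\q_e$, and $h$ vanishes on the fibre of $f^e$ over $\q_e$. This contradicts Lemma \ref{lemmafibres} for $D$. The same applies to $u^{-1}$. Therefore $u$ and all the $u_e$ are units, so $u\in D_0$.
\end{proof}

\section{Proofs of the main results}

Throughout this section $f$ is an endomorphism of a normal germ $X=\Spec A$, and we keep the notation $A_0,I,\m_0,\p,K$. We fix a coefficient field $k\subset A_0$ and an algebraic closure $L$ of $K$. We start by describing $X$ at the generic point of the central fibre.

\begin{proposition}\label{propositionslice}
Let $B$ be the integral closure of $A_0$ in $A_{(\p)}$. Then $B$ is normal and finite over $A_0$, and
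$$
A_{(\p)}\simeq B\hot_kL
$$
as $B$-algebras. In particular the homomorphism $A_0\to A_\p$ is pure.
\end{proposition}

\begin{proof}
Set $D:=A_{(\p)}$ and $D_n:=D/\m_D^n$ for $n\ge2$.

\emph{Step 1. The truncations are defined over $k$.}
Let $r$ be the embedding dimension of $D$, and consider the finite-dimensional $k$-algebra
$$
P:=A_0[T_1,\dots,T_r]/(\m_0,T)^n.
$$
A coefficient field $L\to D_n$ extending $k$, together with a minimal system of generators of the maximal ideal, defines a surjection $P\otimes_kL\to D_n$. Let $\Sigma$ be the set of the kernels of all these presentations, a subset of a Grassmannian of $P\otimes_kL$. We want to show that $\Sigma$ contains a $k$-point.

Let us first see that $\Sigma$ is constructible. Consider the $k$-automorphisms $\Theta$ of $L[T]/(T)^n$ that induce the identity on the residue field. They extend $A_0$-linearly to $P\otimes_kL$. Since $L$ is formally smooth over $k$, any two presentations differ by such a $\Theta$. So if we fix $J\in\Sigma$, then $\Sigma$ is the set of all the $\Theta(J)$. The ideal $J$ has generators with coefficients in a finite extension $L_1$ of a purely transcendental subfield $k(z_1,\dots,z_m)$. For $c\in L_1$ we have Taylor's formula
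$$
\Theta(c)=\sum_{|\alpha|<n}\frac{\partial_z^\alpha c}{\alpha!}\,(\Theta(z)-z)^\alpha.
$$
Thus $\Theta(J)$ has generators that depend polynomially on the coefficients of the $\Theta(z_i)-z_i$ and of the $\Theta(T_j)$. These elements of $(T)$ are arbitrary, except that the linear part of $\Theta(T)$ is invertible. The colength of $\Theta(J)$ is constant, so $\Sigma$ is the image of a morphism of $L$-varieties.

The group $\Gal(L/K)$ acts on $D$ and fixes $A$. Since $\p$ is inert, $\varphi$ extends to an automorphism of $D$. Conjugating by $\varphi^e$ we obtain an action of $\Gal(L/\varphi^e(K))$ on $D$ that fixes $\varphi^e(A)\supset A_0$. Hence this group preserves $\Sigma$, and the Zariski closure $\overline\Sigma$ is defined over $\varphi^e(K)$. This holds for all $e$, so $\overline\Sigma$ is defined over $k$ by Proposition \ref{propositioninert}c). Its $k$-points are then dense, and one of them lies in the dense constructible subset $\Sigma$. We obtain an $A_0$-subalgebra $B_n\subset D_n$ with $D_n\simeq B_n\otimes_kL$.

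\emph{Step 2. Passing to the limit.}
Fix a coefficient field $L\to D$ extending $k$. For this choice, too, the map $B_n\otimes_kL\to D_n$ is surjective, hence bijective by comparing lengths. By Lemma \ref{lemmalimit} the $A_0$-algebras $B_{n+1}/\m_{B_{n+1}}^n$ and $B_n$ are isomorphic, so the $B_n$ are the truncations of a complete local $A_0$-algebra $B$. Applying the lemma over $L$ we get $D\simeq B\hot_kL$.

The ring $B$ is normal by faithful flatness, and it is finite over $A_0$ because $D/\m_0D$ is Artinian. If $B\subset B'\subset D$ with $B'$ normal and finite over $B$, then $B'\otimes_BD=B'\hot_kL$ is a domain that is finite over $D$ and retracts onto $D$. Thus $B'=B$, and $B$ is the integral closure of $A_0$. Finally $A_0\to B$ splits and $B\to D$ is faithfully flat, which gives the purity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theoremstructure}]
\emph{Step 1. Construction of the cover.}
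Let $D=A_{(\p)}$ and $B$ be as above. The integral closure $C=B\cap A$ of $A_0$ in $A$ is finite over $A_0$. The rings $\varphi(C)\subset C$ are normal and have the same degree over $A_0$, so they are equal. Hence $C=A_0$, and $\Frac A_0$ is algebraically closed in $\Frac A$.

Let $B'$ be the normalisation of $A_0$ in the Galois closure of $\Frac B$, and let $G$ be the Galois group. Then $\Frac A\otimes_{\Frac A_0}\Frac B'$ is a field, Galois over $\Frac A$ with group $G$. Let $\tilde A$ be the normalisation of $A$ in this field, and set $\tilde X:=\Spec\tilde A$. The automorphism $\varphi$ of $D$ preserves $B$, and its restriction extends to an automorphism $\sigma$ of $B'$. Then $\tilde\varphi:=\varphi\otimes\sigma$ defines a lifting $\tilde f$ of $f$, and $\tilde\varphi\,G=G\,\tilde\varphi$.

The ring $\tilde\varphi^e(\tilde A)$ is therefore $G$-stable, with invariants $\varphi^e(A)$. So $\tilde A_0$ is $G$-stable with invariants $A_0$. It contains $B'$, hence
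$$
\tilde A_0=B'.
$$
By Proposition \ref{propositioninert}b) for $\tilde X$, there is only one prime $\tilde\p$ of $\tilde A$ over $\p$. On the other hand normalisation commutes with regular base change, so
$$
\tilde A\otimes_AD\simeq\prod_{\iota}B'\otimes_{\iota,B}D\simeq\prod_{\iota}B'\hot_kL,
$$
where $\iota$ runs over the $A_0$-embeddings $B\to B'$. The stabiliser in $G$ of the factor indexed by $\iota$ is the subgroup fixing $\iota(B)$. It is also the inertia group of $\tilde\p$, so it does not depend on $\iota$. This shows that $B'=B$. Consequently $\tilde X\to X$ is \'etale over $\p$, and $\tilde A_{(\tilde\p)}\simeq\tilde A_0\hot_kL$.

Let $\fa\ne0$ be the radical ideal of the branch locus of $\Spec B\to X_0$; it satisfies $\varphi(\fa)=\fa$. The cover $\tilde X\to X$ is \'etale outside $V(\fa A)$. Thus a branch divisor would be a minimal prime of $\fa A$. By Proposition \ref{propositioninert} it would be contained in $\p$, where the cover is \'etale. So the cover is quasi-\'etale.

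We replace $X$ by $\tilde X$ and set $Y:=X_0$. The morphism $\pi\colon X\to Y$ has a section and satisfies a), and now
\begin{equation}\label{generic}
A_{(\p)}\simeq A_0\hot_kL.
\end{equation}
The map $f$ is superattracting on $F:=\Spec A/\m_0A$, and it has degree $\deg(f)$ there because $\p$ is inert. It remains to prove that $\pi$ is flat and $F$ is normal.

\emph{Step 2. Localisation.}
Let $Z\subset F$ be the union of the non-normal locus of $F$ and of the support of $\Tor_1^{A_0}(k,A)$. By the local criterion for flatness we have to show that $Z$ is empty. Note that $\p\notin Z$ by \eqref{generic}.

If $f(\q')=\q$, the trace makes $A_{(\q)}$ a direct summand of $A_{(\q')}$. Flatness over $A_0$ and normality modulo $\m_0$ descend to direct summands, and they are not affected by the automorphism $\varphi|_{A_0}$. Hence $f^{-1}(Z)\subset Z$.

Suppose that $\q$ is a generic point of $Z$. By Lemma \ref{lemmainvariance} we can assume that $f$ acts on $S:=A_{(\q)}$. Let $S=S_0\oplus J$ be the Fitting decomposition, so $A_0\subset S_0$. At the non-closed points of $V(\m_0S)$ the ring $S$ is flat over $A_0$ with normal fibre. Let $\p'$ be the largest inert prime of $S$. Since $\q\supsetneq\p$, the point $\q$ is not inert, so $\p'$ is one of these non-closed points. By Proposition \ref{propositionslice} the map $S_0\to S_{\p'}$ is pure. It follows that $S_0$ is flat over $A_0$ and that $\bar S_0:=S_0/\m_0S_0$ is a normal domain.

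\emph{Step 3. Flatness.}
The $S$-module
$$
T:=\Tor_1^{A_0}(k,S)=\Tor_1^{A_0}(k,J)
$$
has finite length. The map $\varphi$ acts semilinearly on $T$, and the trace shows that this action is injective. For $e\gg0$ the action of $\varphi^e$ factors through $\Tor_1^{A_0}(k,\m_S^M)\to T$, with $M$ as large as we like. Apply the Artin--Rees lemma to the cycles of a complex of finite free $S$-modules computing $T$. It shows that the image of this map lies in $\m_S^{M-c}T$ for a constant $c$, so it is zero for $M\gg0$. Hence $T=0$.

\emph{Step 4. Normality.}
Write $\bar S:=S/\m_0S=\bar S_0\oplus\bar J$. The traces $t_e$ descend to $\bar S$, so $\varphi$ is injective on $\bar S$. The nilradical has finite length, so it meets a high power of the maximal ideal trivially. It is contained in $\bar J$, so it is killed by some $\varphi^e$. Thus $\bar S$ is reduced. By Proposition \ref{propositioninert} all the minimal primes of $\m_0S$ lie in $\p'$, and $\bar S_{\p'}$ is a domain. Hence $\bar S$ is a domain.

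Let $N=N_0\oplus J_N$ be the Fitting decomposition of the normalisation $N$ of $\bar S$. We have $\bar S_0\subset N_0$ and $\bar J\subset J_N$, and $N/\bar S$ has finite length. Let $b=x/y\in J_N$ with $x,y\in\bar S$. For $e\gg0$ the element $\varphi^e(b)$ lies in the conductor. Applying $t_e$ to $\varphi^e(x)=\varphi^e(y)\varphi^e(b)$ we get $b=t_e(\varphi^e(b))\in\bar S$. So $J_N\subset\bar S$.

The domain $N_0\simeq N/J_N$ is finite over $\bar S_0$. If $\bar S_0$ is a field, it is algebraically closed, so $N_0=\bar S_0$. Otherwise the conductor contains a non-zero $x\in\bar S_0$. Then $xN_0\subset\bar S\cap N_0=\bar S_0$, and $N_0=\bar S_0$ by normality. In both cases $N=\bar S$. Together with Step 3 this contradicts $\q\in Z$.
\end{proof}

For the splitting theorem we need to know that an endomorphism of a klt singularity is strongly ramified.

\begin{lemma}\label{lemmaskoda}
Suppose that $X$ is of klt type and $f$ is not invertible. Then for every $j$ there is an $e$ such that
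$$
1\in\m^j\cdot H^0(X,\sO_X(R_e)).
$$
In particular $f$ is not quasi-\'etale.
\end{lemma}

\begin{proof}
Let $n=\dim X$. Choose a non-zero $h\in I$, an effective $\Gamma$ and $\varepsilon>0$ such that $(X,\Gamma+\varepsilon\dv h)$ is klt. Set $\Delta:=(f^e)^*\Gamma-R_e$. By \eqref{discrepancy} the fractional multiplier ideal $\mathcal J(\Delta+\varepsilon\dv\varphi^e(h))$ contains $1$. For $e\gg0$ we have $\varepsilon\ord_\m\varphi^e(h)\ge j+n$, so $1\in\mathcal J(\Delta;\m^{j+n})$. Skoda's theorem \cite[\S9.6]{Laz04}, whose proof needs only relative vanishing, gives $\mathcal J(\Delta;\m^{j+n})\subset\m^j\mathcal J(\Delta)$. Finally $\mathcal J(\Delta)\subset\sO_X(R_e)$ because $\Delta\ge-R_e$.
\end{proof}

\begin{proposition}\label{propositiontrace}
Suppose that $X\to X_0$ is flat with normal central fibre $F$, and that one of the hypotheses of Theorem \ref{theoremsplitting} holds. Then for every $c\in A\setminus\p$ there are an $e\ge0$ and an $e$-trace $\tau$ with $\tau(c)=1$.
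\end{proposition}

\begin{proof}
Let $\fc$ be the ideal generated by $\m_0$ and all the $\tau(c)$, where $\tau$ is an $e$-trace for some $e\ge0$. It is enough to show that $\fc=A$. If $\tau$ is an $e$-trace, $\tau'$ an $e'$-trace and $a\in A$, then $\tau'(a\,\tau(\cdot))$ is an $(e+e')$-trace. Thus $\fc$ is preserved by all traces.

Let $\q\in V(\fc)$ and $S:=A_{(\q)}$. The base change of $f^e$ to $S$ is a disjoint union of transversal germs $\Spec S_i$ at the points of $f^{-e}(\q)$. Since $\operatorname{Hom}$ commutes with flat base change, every $S$-linear map $S_i\to S$ sends $\fc S_i$ into $\fc S$. Applying this to the trace we get $\fc S_i\ne S_i$. Hence $f^{-1}(V(\fc))\subset V(\fc)$.

Suppose now that $\q$ is a generic point of $V(\fc)$. By Lemma \ref{lemmainvariance} an iterate $f'$ of $f$ acts on $X':=\Spec S$. Since $c\in\q$, the point $\q$ is not inert, so $f'$ is not invertible. The proper ideal $\fc S$ contains some $\m_S^j$ and is preserved by all the traces for $f'$. Let $R'_e$ be the ramification divisor of $f'^e$. Then
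\begin{equation}\label{notone}
1\notin\m_S^j\cdot H^0(X',\sO_{X'}(R'_e))\quad\text{for all }e,
\end{equation}
since $1=\sum y_iu_i$ would give $1=\sum t_e(u_iy_i)\in\fc S$. If $X$ is of klt type, this contradicts Lemma \ref{lemmaskoda}.

Suppose instead that $rK_X$ is Cartier and $F$ is of klt type. The classes of the $R'_e$ lie in the $r$-torsion of the class group of $X'$. This is a quotient of $H^1_{\text{\'et}}(X'_{\mathrm{reg}},\mu_r)$, which is finite by \cite[XIX, Thm.5.1]{SGA4}. If $R'_1\ne0$, the sequence $R'_e$ is strictly increasing, and we can find $e_0<\dots<e_j$ such that the $R'_{e_i}$ are linearly equivalent. The product $h\in\m_S^j$ of the equations of their successive differences satisfies $\dv h\le R'_{e_j}$, contradicting \eqref{notone}. So $f'$ is quasi-\'etale.

The germ $F':=\Spec S/\m_0S$ is of klt type, and $f'|_{F'}$ is not invertible by Nakayama's lemma. By Lemma \ref{lemmaskoda} it ramifies over some point $\eta$ of codimension one in $F'$. By the fibrewise criterion $f'$ is flat over $\eta$. Its discriminant then defines a branch divisor through $\eta$, a contradiction.
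\end{proof}

\begin{proof}[Proof of Theorem \ref{theoremsplitting}]
The hypotheses pass to $\tilde X$, so we can suppose that $X=\tilde X$ and $Y=X_0$. Set $\bar A:=A/\m_0A$. Write $A=A_0[[x_1,\dots,x_m]]/J$ and $\bar A=k[[x]]/\bar J$.

\emph{Step 1. Lifting derivations.}
We claim that for every $A_0$-module $N$ of finite length and every derivation $\delta\colon A_0\to N$ there is a derivation
$$
\nabla\colon A\to N\otimes_{A_0}A,\qquad\nabla(a)=\delta(a)\otimes1\ \text{ for }a\in A_0.
$$
Let $\partial\colon A_0[[x]]\to A^m$ be given by the partial derivatives. By flatness $J\otimes_{A_0}k=\bar J$. So by the Jacobian criterion for the domain $\bar A$, the linear map $\partial\colon J/J^2\to A^m$ is injective after tensoring with $K$. Thus it is split injective at $\p$: there are $c\notin\p$ and a linear map $\rho\colon A^m\to J/J^2$ such that $\rho\circ\partial$ is multiplication by $c$.

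Applying $\delta$ to the coefficients gives a derivation $\hat\delta\colon A_0[[x]]\to N\otimes_{A_0}A$, which is $A$-linear on $J/J^2$. The derivation $c\,\hat\delta-\hat\delta\circ\rho\circ\partial$ vanishes on $J$. Hence $\delta\otimes c$ extends to $A$, and $c$ does not depend on $(N,\delta)$.

By Proposition \ref{propositiontrace} there is an $e$-trace $\tau$ with $\tau(c)=1$. Set $\sigma:=\varphi^e|_{A_0}$, and let $N'$ be the group $N$ on which $a\in A_0$ acts as $\sigma^{-1}(a)$. Then $\delta':=\delta\circ\sigma^{-1}$ is a derivation $A_0\to N'$, so $\delta'\otimes c$ extends to a derivation $\nabla'\colon A\to N'\otimes_{A_0}A$. The map $1\otimes\tau\colon N'\otimes_{A_0}A\to N\otimes_{A_0}A$ is well defined, and
$$
\nabla:=(1\otimes\tau)\circ\nabla'\circ\varphi^e
$$
is a derivation. On $A_0$ it equals $\delta\otimes\tau(c)=\delta\otimes1$, which proves the claim.

\emph{Step 2. Trivialising the family.}
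We can suppose that $\m_0\ne0$. A divisorial valuation centred at $\m_0$ gives a local embedding of $k$-algebras $A_0\subset\kappa[[t]]$. Set $\fa_n:=A_0\cap(t^n)$ and $A_n:=A/\fa_nA$. By Chevalley's lemma the $\fa_n$ define the $\m_0$-adic topology. We construct compatible $k$-algebra sections $s_n\colon\bar A\to A_n$, starting with $s_1=\mathrm{id}$.

Suppose that $s_n$ is given. By flatness it induces an isomorphism
\begin{equation}\label{trivial}
A_0/\fa_n\otimes_k\bar A\simeq A_n,
\end{equation}
and the kernel of $A_{n+1}\to A_n$ is the square-zero ideal $V\otimes_k\bar A$, where $V:=\fa_n/\fa_{n+1}$. Lift $k[[x]]\to\bar A\to A_n$ to a homomorphism $\alpha\colon k[[x]]\to A_{n+1}$. Then $\alpha(\bar J)\subset V\otimes_k\bar A$.

Let $\delta\colon A_0\to\kappa[[t]]/(t^n)$ be the derivative with respect to $t$, and let $N$ be the $A_0$-module generated by its image. Then $\delta$ kills $\fa_{n+1}$, and $N$ has finite length and is killed by $\fa_n$. Since we are in characteristic zero, $\delta$ is injective on $V$; let $\lambda\colon N\to V$ be a $k$-linear left inverse. By Step 1 and \eqref{trivial} we obtain a derivation
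$$
\nabla\colon A_{n+1}\to N\otimes_{A_0}A\simeq N\otimes_k\bar A,
$$
whose restriction to $V\otimes_k\bar A$ is $\delta\otimes1$. Thus
$$
\theta:=(\lambda\otimes1)\circ\nabla\circ\alpha\colon k[[x]]\to V\otimes_k\bar A
$$
is a $k$-derivation that agrees with $\alpha$ on $\bar J$. The homomorphism $\alpha-\theta$ kills $\bar J$ and defines $s_{n+1}$. In the limit \eqref{trivial} gives $A\simeq A_0\hot_k\bar A$.
\end{proof}

In order to apply the splitting theorem without any assumption on $K_X$, we construct a boundary by averaging. Push-forwards of ramification divisors are used in a similar way in \cite{Yos26}.

\begin{lemma}\label{lemmaklt}
Suppose that $X$ is klt away from its closed point, and that $f$ is neither invertible nor superattracting. Then $X$ is of klt type.
\end{lemma}

\begin{proof}
Let $\Gamma$ be $1/r$ times a general member of $|-rK_X|$, with $r\ge2$ sufficiently divisible. By Bertini's theorem $(X,\Gamma)$ is klt away from the closed point. By hypothesis $\m_0\ne0$ and there is a non-zero $h\in I$. A log resolution of $\Gamma$, $h$, $\m_0A$ and $\m$ gives constants $\varepsilon,C>0$ such that
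\begin{equation}\label{bound}
a(w,\Gamma)\ge\varepsilon\,w(\m_0)+\varepsilon\,w(h)-C\,w(\m)
\end{equation}
for all divisorial valuations $w$.

Set $d:=\deg(f^e)$ and $\Gamma_e:=\frac1df^e_*(\Gamma+R_e)$. Write $r((f^e)^*K_X+R_e+\Gamma)=\dv u$. Then $rd(K_X+\Gamma_e)=\dv\Nm(u)$, so $K_X+\Gamma_e$ is $\Q$-Cartier. Let $v$ be a divisorial valuation, and let $w_i$ be the valuations with $w_i\circ\varphi^e=v$. We have $v(\Nm u)=\sum n_iw_i(u)$, where the local degrees $n_i$ add up to $d$. By \eqref{discrepancy} we also have $a(w_i,\Gamma)=a(v,-K_X)-w_i(u)/r$. Hence
$$
a(v,\Gamma_e)=\sum_i\frac{n_i}{d}\,a(w_i,\Gamma).
$$
In particular $(X,\Gamma_e)$ is klt away from the closed point. Let $v$ be centred at $\m$, and set $M:=\ord_\m\varphi^e(h)$. Then $w_i(\m_0)=v(\m_0)$ and $w_i(\m)\le v(h)/M$. Applying \eqref{bound} to $v$ and to the $w_i$ we get, for rational $0<\eta<1$,
$$
a\bigl(v,(1-\eta)\Gamma_e+\eta\Gamma\bigr)\ge\varepsilon\,v(\m_0)-\eta\,C\,v(\m)+\Bigl(\eta\,\varepsilon-\frac CM\Bigr)v(h).
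$$
Since $v(\m_0)\ge v(\m)>0$, this is positive for all such $v$ if we choose first $\eta<\varepsilon/C$ and then $e\gg0$.
\end{proof}

\begin{corollary}\label{corollaryquotient}
Let $X$ be a normal germ whose transversal germs at the non-closed points are quotient singularities. If $X$ has an endomorphism that is neither invertible nor superattracting, then $X$ is a quotient singularity.
\end{corollary}

\begin{proof}
By Lemma \ref{lemmaklt} and Theorem \ref{theoremsplitting} we have $\tilde X\simeq Y\times F$, and both factors have positive dimension. By purity of the branch locus $\tilde X$ has quotient singularities at its non-closed points. Its transversal germs at the generic points of $\{0\}\times F$ and $Y\times\{0\}$ are obtained from $Y$ and $F$ by extending the coefficient field. Representations of finite groups are defined over $k$, so $Y$ and $F$ are quotient singularities by Lemma \ref{lemmalimit}. Hence $X$ is a finite image of a regular germ, and we conclude by Theorem \ref{theoremgurjar}.
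\end{proof}

\begin{proof}[Proof of Corollary \ref{corollaryglobal}]
By Artin approximation a point of $X$ lies outside $\Nq(X)$ if and only if its transversal germ is a quotient singularity. Thus $f^{-1}(\Nq(X))\subset\Nq(X)$ by Theorem \ref{theoremgurjar}, and by Lemma \ref{lemmainvariance} we can suppose that $f^{-1}(Z)=Z$.

The transversal germ at the generic point of $Z$ has quotient singularities at its non-closed points, but it is not a quotient singularity. By Corollary \ref{corollaryquotient} the induced endomorphism is invertible or superattracting. After a further iteration these are the cases a) and b).

Finally suppose that $f^*H\simeq mH$ with $H$ ample and $m>1$. Then $f|_Z$ has degree $m^{\dim Z}$, whereas $f$ has degree $m^{\dim X}$. This excludes a).
\end{proof}

\begin{thebibliography}{KWY26}

\bibitem[AE05]{AE05} I.~M. Aberbach and F.~Enescu, \emph{The structure of $F$-pure rings}, Math. Z. 250 (2005), 791--806.

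\bibitem[AIM06]{AIM06} L.~L. Avramov, S.~Iyengar and C.~Miller, \emph{Homology over local homomorphisms}, Amer. J. Math. 128 (2006), 23--90.

\bibitem[BDF12]{BDF12} S.~Boucksom, T.~de Fernex and C.~Favre, \emph{The volume of an isolated singularity}, Duke Math. J. 161 (2012), 1455--1520.

\bibitem[BH14]{BH14} A.~Broustet and A.~H\"oring, \emph{Singularities of varieties admitting an endomorphism}, Math. Ann. 360 (2014), 439--456.

\bibitem[Fav10]{Fav10} C.~Favre, \emph{Holomorphic self-maps of singular rational surfaces}, Publ. Mat. 54 (2010), 389--432.

\bibitem[Fin26]{Fin26} \emph{Finite covers and quotient singularities}, preprint, arXiv:2612.24504 (2026).

\bibitem[GR21]{GR21} W.~Gignac and M.~Ruggiero, \emph{Local dynamics of non-invertible maps near normal surface singularities}, Mem. Amer. Math. Soc. 272 (2021); arXiv:1704.04726.

\bibitem[HKV09]{HKV09} C.~Huneke, D.~Katz and J.~Validashti, \emph{Uniform equivalence of symbolic and adic topologies}, Illinois J. Math. 53 (2009), 325--338.

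\bibitem[KM98]{KM98} J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.

\bibitem[KWY26]{KWY26} T.~Kawakami, J.~Witaszek and S.~Yoshikawa, \emph{Endomorphisms and higher Du Bois singularities}, arXiv:2612.29848 (2026).

\bibitem[Laz04]{Laz04} R.~Lazarsfeld, \emph{Positivity in algebraic geometry II}, Springer, 2004.

\bibitem[LM22]{LM22} S.~Lyu and T.~Murayama, \emph{The relative minimal model program for excellent algebraic spaces and analytic spaces in equal characteristic zero}, arXiv:2209.08732 (2022).

\bibitem[Mur25]{Mur25} T.~Murayama, \emph{Relative vanishing theorems for $\mathbf Q$-schemes}, Algebr. Geom. 12 (2025).

\bibitem[Nag62]{Nag62} M.~Nagata, \emph{Local rings}, Interscience, 1962.

\bibitem[Ree89]{Ree89} D.~Rees, \emph{Izumi's theorem}, in: Commutative algebra (Berkeley, 1987), Springer, 1989, 407--416.

\bibitem[Rug12]{Rug12} M.~Ruggiero, \emph{Rigidification of holomorphic germs with noninvertible differential}, Michigan Math. J. 61 (2012), 161--185.

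\bibitem[SGA4]{SGA4} M.~Artin, A.~Grothendieck and J.-L. Verdier, \emph{Th\'eorie des topos et cohomologie \'etale des sch\'emas}, Tome 3, Lecture Notes in Math. 305, Springer, 1973.

\bibitem[Tem08]{Tem08} M.~Temkin, \emph{Desingularization of quasi-excellent schemes in characteristic zero}, Adv. Math. 219 (2008), 488--522.

\bibitem[Wah90]{Wah90} J.~Wahl, \emph{A characteristic number for links of surface singularities}, J. Amer. Math. Soc. 3 (1990), 625--637.

\bibitem[Yos22]{Yos22} S.~Yoshikawa, \emph{Singularities of non-$\Q$-Gorenstein varieties admitting a polarized endomorphism}, Int. Math. Res. Not. (2022), no. 13, 10095--10119.

\bibitem[Yos26]{Yos26} S.~Yoshikawa, \emph{Construction of log Calabi--Yau boundaries from int-amplified endomorphisms}, arXiv:2610.09437 (2026).

\bibitem[Zha17]{Zha17} Y.~Zhang, \emph{On isolated singularities with a noninvertible finite endomorphism}, Adv. Math. 308 (2017); arXiv:1510.02731.

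\end{thebibliography}

\end{document}
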